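\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

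\title[The Manakov System and Almost Periodicity]{Failure of Asymptotic Almost Periodicity \\ for the Manakov System on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the almost periodicity in time of spatially periodic solutions, known for the Korteweg--de Vries and defocusing nonlinear Schr\"odinger equations, does not extend to the integrable Manakov system, even asymptotically. For either sign of the nonlinearity we construct solutions whose orbits are precompact in $C^\infty$ and arbitrarily small in any given Sobolev norm, but along which the time averages of a continuous quadratic observable diverge. In particular, the system has no Birkhoff coordinates near zero.

The obstruction lies in the behavior of the Floquet projections at infinity. As in the criterion of Gesztesy and Tkachenko for Hill operators, this behavior is not controlled by the smoothness of the potential.
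\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper decides whether all solutions of the Manakov system on the circle,
\begin{equation}\label{man}
iu_t+u_{xx}+2\kappa|u|^2u=0,\quad u(t,x)\in\C^2,\quad x\in\T=\R/2\pi\Z,\quad \kappa=\pm1,
\end{equation}
are almost periodic in time, at least asymptotically. The answer is negative in both the focusing case $\kappa=1$ and the defocusing case $\kappa=-1$, even for small smooth solutions. We begin with the history that suggests the opposite answer. The notions of almost periodicity are recalled in Appendix \ref{A}.

For the Korteweg--de Vries equation on the circle, almost periodicity in time was conjectured by Lax \cite{La75} and proved by McKean and Trubowitz \cite{MT76}. It has since become one of the standard conclusions drawn from integrability. It holds for the scalar defocusing nonlinear Schr\"odinger (NLS) equation \cite{GK14} and for the Benjamin--Ono equation \cite{GK21}. For the scalar focusing NLS equation it holds near zero \cite{KLTZ09} and on an open dense set of data \cite{KT20}. The last four results come from Birkhoff coordinates, in which the flow rotates each coordinate at constant speed.

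Several kinds of exceptions are known. Almost periodicity can be lost when the data are only almost periodic in space \cite{CKV24}, \cite{Pre26}. Orbits of the cubic Szeg\H{o} equation can be unbounded in high Sobolev norms \cite{GG17}. Finally, unstable tori can carry homoclinic orbits \cite{LM94}. These are not almost periodic, but they approach almost periodic motions as $t\to\pm\infty$. For an integrable equation on the circle with precompact orbits, the natural expectation is therefore \emph{asymptotic} almost periodicity.

The system \eqref{man}, integrated by Manakov \cite{Ma74}, is the basic model for the propagation of polarized light in a Kerr medium. Its quasi-periodic finite-gap solutions are constructed in \cite{AHH90}, \cite{EEI07}. Instabilities of plane waves and the associated homoclinic orbits are studied in \cite{FMMW00}, \cite{WF00}. These solutions conform to the above expectation. We know of no earlier result that proves or refutes it for general solutions of \eqref{man}, even for small smooth defocusing ones.

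Our approach has a parallel in the work of Gesztesy and Tkachenko \cite{GT09}. They showed that a Hill operator is a spectral operator of scalar type precisely when certain quotients are bounded on its spectrum. The numerators are the (suitably weighted) entries of the trace-free part of the monodromy matrix, and the denominator is the derivative of the discriminant. They also showed that such a quotient can misbehave at infinity however smooth the potential is: smoothness makes the small quantities involved decay, but says nothing about their ratios \cite[Sect.\ 8]{GT09}. We use none of their theorems, but we consider a similar quotient for a nonlinear flow.

Two of the three Floquet multipliers of the Lax operator of \eqref{man} merge at infinity. The corresponding projections are again given by a trace-free matrix divided by an isospectral function, see \eqref{proj}. If the two vanish to finite order at infinity, the quotient has a limit. This limit is a conserved direction in $\R^3$, which we call the \emph{axis}, and the time average of the spin current must be parallel to it. We show that arbitrarily small perturbations can raise the order of vanishing, and can tilt the axis at the cost of lowering the order by one. Alternating the two operations produces a smooth potential for which the quotient has no limit. The time averages of the corresponding solution follow the successive axes on successive time scales.

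Several other ingredients have precedents. The expansion of a monodromy matrix into nonlocal charges goes back to L\"uscher and Pohlmeyer \cite{LP78}. The control of Sobolev norms by a spectral invariant at imaginary spectral parameter follows Killip, Vi\c{s}an, and Zhang \cite{KVZ18}. Integrable-looking systems without time averages were found by Furstenberg \cite{Fu61}, and our iteration is in the spirit of Anosov and Katok \cite{AK70}. That many projections onto nearby lines turn a vector almost without shortening it is familiar from quantum measurement theory \cite{AV80}.

Section \ref{s2} develops the Floquet theory that we need, and Section \ref{s3} states the results. Section \ref{s4} treats isospectral classes. The two operations are constructed in Section \ref{s5}, and the starting point of the iteration in Section \ref{s6}. Section \ref{s7} completes the proofs, and Section \ref{s8} comments on their scope.

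\section{Preliminaries on the Manakov System and Floquet Theory}\label{s2}

Fix $\kappa\in\{1,-1\}$. Elements of $\C^2$ are columns, $*$ denotes the adjoint, and $|\cdot|$ is the Euclidean or operator norm. For vector- or matrix-valued functions on $\T$ we write $\av f$ for the mean value, $\hat f(k)=\av{fe^{-ikx}}$, $D=-i\partial_x$, and
\[
\|f\|_s^2=\sum_{k\in\Z}(1+k^2)^s|\hat f(k)|^2,\qquad |f|_{\cW}=\sum_{k\in\Z}|\hat f(k)|\le C\|f\|_1 .
\]
The norm of the Wiener algebra $\cW$ is submultiplicative. The operator $D^{-1}$ has the symbol $1/k$ for $k\ne0$ and annihilates constants. The spaces $H^s$ and $C^\infty$ consist of $\C^2$-valued functions on $\T$. Polynomial maps and differentials on them are understood over $\R$.

Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices, and extend the dot and cross products bilinearly to $\C^3$. For $2\times2$ matrices,
\begin{equation}\label{pauli}
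2M=(\tr M)I+\tr(\sigma M)\cdot\sigma,\qquad \tr(\sigma[M,M'])=i\tr(\sigma M)\times\tr(\sigma M').
\end{equation}
The Stokes vector of $a\in\C^2$ is $S(a)=\tr(\sigma aa^*)\in\R^3$. It satisfies
\begin{equation}\label{stokes}
|S(a)|=|a|^2,\qquad 2|p^*a|^2=|p|^2|a|^2+S(p)\cdot S(a).
\end{equation}
The map $S$ is homogeneous and intertwines the actions of $SU(2)$ and $SO(3)$. Hence it is onto, and its differential is onto at every $a\ne0$.

We recall the elementary Cauchy theory. Since $H^1$ is an algebra, \eqref{man} is locally well posed in $H^1$. The mass $\av{|u|^2}$ and the energy $\av{|u_x|^2-\kappa|u|^4}$ are conserved, and they bound $\|u\|_1$ by the Gagliardo--Nirenberg inequality. Thus \eqref{man} defines a global flow $\Phi^t$, continuous on $\R\times H^1$. Smooth data give smooth solutions, by Gronwall's lemma and the bound $\||u|^2u\|_s\le C_s\|u\|_1^2\|u\|_s$.

For $z\in\C$ introduce the $3\times3$ matrices
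\begin{equation}\label{UV}
U=\begin{pmatrix}0&u\\ \kappa u^*&-z\end{pmatrix},\qquad
V=\begin{pmatrix}\kappa uu^*&iu_x-zu\\ -\kappa(iu_x^*+zu^*)&z^2-\kappa|u|^2\end{pmatrix}.
\end{equation}
A direct computation shows that \eqref{man} is equivalent to $U_t-V_x+i[U,V]=0$, that is, to
\begin{equation}\label{lax}
\cL_t=i[V,\cL],\qquad \cL=\cL(z)=U-D.
\end{equation}

We look for a $3\times2$ matrix solution of $\cL\Psi=0$ in the Floquet form $\Psi=X(x)e^{ixK}$. Here $K$ is a constant $2\times2$ matrix and $X$ is periodic, with upper $2\times2$ block $g$ and last row $h$. We normalize by $\av g=I$. The equation becomes $\cL X=XK$, or
\begin{equation}\label{gh}
Dg+gK=uh,\qquad (z+D)h+hK=\kappa u^*g.
\end{equation}
In particular $K=\av{uh}$. With $R=(z+D)^{-1}$, we solve \eqref{gh} by the series $g=I+\sum_{d\ge1}g_d$, $h=\sum_{d\ge1}h_d$, where $h_1=\kappa Ru^*$ and
\begin{equation}\label{rec}
\begin{split}
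g_d&=D^{-1}\Big(uh_d-\sum_{a+b=d}g_a\av{uh_b}\Big),\quad d\ge1,\\
h_d&=R\Big(\kappa u^*g_{d-1}-\sum_{a+b=d}h_a\av{uh_b}\Big),\quad d\ge2.
\end{split}
\end{equation}
The indices $a,b$ are positive.

\begin{lemma}\label{l2.1}
For every ball in $H^1$ there is $y_0$ such that these series converge in $\cW$, uniformly for $u$ in the ball and $|\Im z|\ge y_0$. Their sums solve \eqref{gh} with $K=K(z;u)=\av{uh}$. They are holomorphic in $z$ and continuously differentiable in $u$, and
\begin{equation}\label{crude}
|g-I|_{\cW}+|h|_{\cW}+|K|\le C|\Im z|^{-1},\qquad |h-\kappa Ru^*|_{\cW}\le C|\Im z|^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{rec}, $g_d$ and $h_d$ are sums of monomials in $u,u^*$ of degrees $2d$ and $2d-1$, formed with the operations $R$, $D^{-1}$, and $\av{\cdot}$. By induction, the number $p$ of factors $R$ in such a monomial satisfies $d\le p<2d$. The generating functions $G(\xi)$, $H(\xi)$ of the numbers of monomials solve $G=H+GH$ and $H=\xi(1+G)+H^2$. They are analytic at $0$ by the implicit function theorem, so there are at most $C^d$ monomials.

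On $\cW$ the operator $R$ has norm at most $|\Im z|^{-1}$, and the other two operations have norm at most $1$. Hence $g_d$, $h_d$, and their differentials in $u$ are bounded by $(C'/|\Im z|)^d$ for $|\Im z|\ge1$. Summing \eqref{rec} gives \eqref{gh} and \eqref{crude}.
\end{proof}

All asymptotic expansions below refer to $z=iy$, $y\to\pm\infty$.

\begin{lemma}\label{l2.2}
There are matrix-valued polynomials $E_j$, $j\ge2$, such that for every real $s\ge1$,
\begin{equation}\label{exp}
K(z;u)=\kappa\sum_{k\in\Z}\frac{\hat u(k)\hat u(k)^*}{z-k}+\sum_{2\le j<2s+2}E_j(u)z^{-j}+O(|z|^{-2s-2}),
\end{equation}
uniformly on bounded subsets of $H^s$. Each $E_j$ is a finite sum of forms
\begin{equation}\label{form}
\sum_{k_1-k_2+\dots-k_{2d}=0}b(\bk)\,\hat u(k_1)\hat u(k_2)^*\cdots\hat u(k_{2d-1})\hat u(k_{2d})^*
\end{equation}
with $2\le d\le j$ and $|b(\bk)|\le C\mu^{j-2}$, where $\mu=\max_l(1+k_l^2)^{1/2}$. It is continuous on $H^{\max\{1,(j-2)/2\}}$, and
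\begin{equation}\label{Ebound}
|E_j(u)|\le C(j,\rho)\|u\|_{(j-2)/2}^2\quad\text{if }\|u\|_1\le\rho.
\end{equation}
In particular, $E_2(u)=\av{uu^*D^{-1}(uu^*)}$.
\end{lemma}
\begin{proof}
If $k_1-k_2+\dots-k_{2d}=0$, the largest $|k_l|$ is at most $2d$ times the second largest. The Cauchy--Schwarz inequality therefore gives, for $s\ge0$ and summation over such $\bk$,
\begin{equation}\label{multi}
\sum_{\bk}\mu^{2s}\prod_{l=1}^{2d}|\hat u_l(k_l)|\le(2d)^s\sum_{a\ne b}\|u_a\|_s\|u_b\|_s\prod_{l\ne a,b}|u_l|_{\cW}.
\end{equation}

The term $\av{uh_1}$ is the first sum in \eqref{exp}. For $d\ge2$, a monomial in $\av{uh_d}$ has the form \eqref{form} with the symbol
\[
c(\bk)\prod_{l=1}^p(z-\eta_l)^{-1}=c(\bk)z^{-p}\varphi(1/y),\qquad\varphi(\tau)=\prod_{l=1}^p(1+i\tau\eta_l)^{-1}.
\]
Here $c$ does not depend on $z$, $|c|\le1$, $d\le p<2d$, and the $\eta_l=\eta_l(\bk)$ are real with $|\eta_l|\le2d\mu$. For real $\tau$ one has $|\varphi^{(m)}(\tau)|\le m!\,(4d^2\mu)^m$.

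Put $\theta=4d^2\mu/|y|$ and $n=\lceil2s\rceil$. The Taylor term of degree $m$ of $\varphi(1/y)$ is bounded by $\theta^m$. The remainder after the terms of degree $m<n$ is bounded by $\min\{\theta^n,2\theta^{n-1}\}\le2\theta^{2s}$. We define $E_jz^{-j}$ by collecting the Taylor terms with $p+m=j$. Then $d\le j$ and $m\le j-2$, as claimed. If $j<2s+2$, all these terms have $m<n$.

By \eqref{multi}, the Taylor terms with $m<n$ and $p+m\ge2s+2$, together with the remainders, contribute at most $\sum_{d\ge2}C^d|y|^{-\max\{2s+2,d\}}=O(|y|^{-2s-2})$. This proves \eqref{exp}. The continuity of $E_j$ and \eqref{Ebound} also follow from \eqref{multi}. The only monomial with $d=p=2$ is $\av{uR(u^*D^{-1}(uRu^*))}$, which gives $E_2$.
\end{proof}

With $E_1=0$ we obtain the complete expansion
\begin{equation}\label{Kj}
K(z;u)\sim\sum_{j\ge1}K_j(u)z^{-j},\qquad K_j(u)=\kappa\sum_{k\in\Z}k^{j-1}\hat u(k)\hat u(k)^*+E_j(u),
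\end{equation}
uniformly on bounded subsets of $C^\infty$. We encode the trace-free part and the discriminant of $K$ by
\[
\lambda(z)=\tr(\sigma K(z)),\qquad\Delta(z)=\lambda(z)\cdot\lambda(z)=(\tr K(z))^2-4\det K(z),
\]
and we set $\ell_j(u)=\Re\tr(\sigma K_j(u))\in\R^3$. Where $\Delta\ne0$, the eigenprojections of $K$ are
\begin{equation}\label{proj}
P_\pm(z)=\frac12\bigg(I\pm\frac{\lambda(z)}{\sqrt{\Delta(z)}}\cdot\sigma\bigg).
\end{equation}
We call them the \emph{Floquet projections}.

\begin{definition}\label{d2.3}
The \emph{order} of $u\in C^\infty$ is the least $r$ with $\ell_r(u)\ne0$. It is infinite if there is no such $r$. If $r<\infty$, the unit vector $\be(u)=\ell_r(u)/|\ell_r(u)|\in\bS^2$ is the \emph{axis} of $u$.
\end{definition}

\begin{lemma}\label{l2.4}
If $u$ has infinite order, then $\lambda$ and $\Delta$ decay faster than any power of $z$. If $u$ has order $r<\infty$, then $\lambda(z)=\ell_rz^{-r}+O(|z|^{-r-1})$ and
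\begin{equation}\label{disc}
\Delta(z)=|\ell_r|^2z^{-2r}+2\ell_r\cdot\tr(\sigma K_{r+1})z^{-2r-1}+O(|z|^{-2r-2}).
\end{equation}
In this case the Floquet projections, suitably labeled, tend to $(I\pm\be(u)\cdot\sigma)/2$.
\end{lemma}
\begin{proof}
Let $Y=\operatorname{diag}(1,1,\kappa)$. The operator $Y\cL(z)$ is the formal adjoint of $Y\cL(\bar z)$. Hence $\Gamma(z)=\av{X(\bar z)^*YX(z)}$ satisfies $\Gamma(z)K(z)=K(\bar z)^*\Gamma(z)$. By \eqref{crude}, $\Gamma(z)\to I$. The trace-free parts of $K(z)$ and $K(\bar z)^*$ are conjugate by $\Gamma(z)$, so the first nonzero one among the trace-free parts of the $K_j$ is Hermitian. In other words, the first nonzero vector $\tr(\sigma K_j)$ is real. All assertions follow.
\end{proof}

\begin{definition}\label{d2.5}
The \emph{isospectral class} $\cI(v)$ of $v\in H^1$ consists of those $w\in H^1$ that have the same mass and energy as $v$, and for which $K(z;w)$ and $K(z;v)$ have the same characteristic polynomial whenever $|\Im z|$ is large.
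\end{definition}

As $v$ ranges over a bounded subset of $H^1$, the classes $\cI(v)$ lie in a fixed ball. By analytic continuation, the characteristic polynomials then agree on a fixed set $|\Im z|>y_0$. Lemma \ref{l2.1} therefore yields
\begin{equation}\label{closed}
w_n\in\cI(v_n),\quad v_n\to v\text{ and }w_n\to w\text{ in }H^1\quad\Longrightarrow\quad w\in\cI(v).
\end{equation}

\section{Principal Results}\label{s3}

The observable in our main theorem is the intensity $|p^*\av{u(t)}|^2$ of the zeroth Fourier mode in a fixed polarization $p$.

\begin{theorem}\label{t3.1}
Let $\kappa=\pm1$, $s\in\N$, $\varepsilon>0$, and $0<\delta<1/4$. There are a number $A>0$ and a solution $u\in C^\infty(\R\times\T;\C^2)$ of \eqref{man} with the following properties. \\
$(i)$ The orbit $\{u(t)\}_{t\in\R}$ is precompact in $C^\infty$, and $\sup_t\|u(t)\|_s<\varepsilon$. \\
$(ii)$ For every unit vector $p\in\C^2$, both as $T\to+\infty$ and as $T\to-\infty$,
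\begin{equation}\label{main}
\begin{split}
\liminf\frac1T\int_0^T|p^*\av{u(t)}|^2\,dt&\le2\delta A,\\
\limsup\frac1T\int_0^T|p^*\av{u(t)}|^2\,dt&\ge(1-2\delta)A.
\end{split}
\end{equation}
$(iii)$ The potential $u(0)$ has infinite order. Every orthogonal projection of rank one in $\C^2$ is a limit point of its Floquet projections $P_\pm(iy)$ as $y\to\infty$.
\end{theorem}

\begin{corollary}\label{c3.2}
Let $\kappa=\pm1$, and let $\cU$ be a neighborhood of zero in $C^\infty$ or in $H^s$, $s\ge0$. \\
$(i)$ Some smooth solution of \eqref{man} stays in $\cU$ and is not asymptotically almost periodic in $L^2$ in either time direction. \\
$(ii)$ There are no Birkhoff coordinates on $\cU$. More precisely, no family of continuous functions $\zeta_j\colon\cU\to\C$ separates points and satisfies $\zeta_j(u(t))=e^{i\omega_jt}\zeta_j(u(0))$ along every smooth solution in $\cU$, with real $\omega_j$ depending on the solution.
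\end{corollary}

The link between parts $(ii)$ and $(iii)$ of Theorem \ref{t3.1} is provided by the spin current and its time averages,
\begin{equation}\label{J}
J(w)=\sum_{k\in\Z}k\,S(\hat w(k)),\qquad J_T(w)=\frac1T\int_0^TJ(\Phi^tw)\,dt,\quad T\ne0.
\end{equation}
Both are continuous maps from $H^1$ to $\R^3$.

\begin{theorem}\label{t3.3}
Let $v\in C^\infty$ have finite order $r$. Then $\cI(v)$ is a compact subset of $C^\infty$, is invariant under the flow, and consists of potentials of order $r$. There is a constant $C(v)$ such that
\begin{equation}\label{align}
\be(\Phi^tw)=\be(w),\qquad|\be(w)\times J_T(w)|\le C(v)/|T|
\end{equation}
for all $w\in\cI(v)$, $t\in\R$, and $T\ne0$.
\end{theorem}

\section{Isospectral Classes and the Proof of Theorem \ref{t3.3}}\label{s4}

\begin{lemma}\label{l4.1}
Let $v\in C^\infty$ and $\|v\|_1\le\rho$. Then $\cI(v)$ is a compact subset of $C^\infty$, and
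\begin{equation}\label{tame}
\|w\|_j\le C(j,\rho)\|v\|_j,\quad w\in\cI(v),\ j\in\N.
\end{equation}
The traces $\tr K_j$ and the order $r$ are constant on $\cI(v)$. If $r<\infty$, so are $|\ell_r|$ and $\ell_r\cdot\ell_{r+1}$.
\end{lemma}
\begin{proof}
Suppose that $\cI(v)$ is bounded in $H^s$, as it is for $s=1$. For $w\in\cI(v)$, compare the trace of \eqref{exp} for $w$ with the trace of \eqref{Kj} for $v$. This shows that $\sum_k|\hat w(k)|^2(z-k)^{-1}$ is a polynomial in $1/z$, of degree less than $2s+2$, plus an error $O(|z|^{-2s-2})$ that is uniform in $w$. Subtract the values at $z=\pm iy$, divide by $y$, and put $\tau=y^2$. For an integer $m$ depending only on $s$ we obtain
\[
\sum_k\frac{|\hat w(k)|^2}{\tau+k^2}=\sum_{l=1}^mb_l(w)\tau^{-l}+O(\tau^{-s-3/2}).
\]
Multiply by $\tau^m$ and take the divided difference of order $m$ at the points $\tau,2\tau,\dots,(m+1)\tau$. This removes polynomials of degree less than $m$ and gives
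\[
\sum_k\frac{k^{2m}|\hat w(k)|^2}{\prod_{l=1}^{m+1}(l\tau+k^2)}=O(\tau^{-s-3/2}).
\]
All terms are nonnegative, so $\sum_{y\le|k|\le2y}|\hat w(k)|^2\le Cy^{-2s-1}$ for large $y$, uniformly in $w$. Thus $\cI(v)$ is bounded in $H^{s+1/4}$. By induction it is bounded in $C^\infty$, and by \eqref{closed} it is compact.

The assertions on constancy now follow by comparing the expansions of $\tr K$ and of $\Delta$, using Lemma \ref{l2.4}. Finally, the constancy of $\tr K_{2j+1}$ and \eqref{Ebound} give
\[
\|D^jw\|_0^2\le C\|v\|_j^2+C\|w\|_{j-1/2}^2\le C\|v\|_j^2+\tfrac12\|D^jw\|_0^2+C'\|w\|_0^2.
\]
Since $\|w\|_0=\|v\|_0$, this proves \eqref{tame}.
\end{proof}

\begin{lemma}\label{l4.2}
Along a smooth solution $u$ of \eqref{man}, and for large $|\Im z|$,
\begin{equation}\label{Kt}
K_t=-2i\big[\av{(Du)h},K\big].
\end{equation}
In particular, $u(t)\in\cI(u(0))$ for all $t$.
\end{lemma}
\begin{proof}
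By Lemma \ref{l2.1} and \eqref{gh}, $X$ and $DX$ are continuously differentiable in $t$ with values in $\cW$. Let $G$ be the mean of the upper block of $VX$. By \eqref{gh} and integration by parts,
\[
G=\av{u(\kappa u^*g-zh)}-\av{(Du)h}=K^2-2\av{(Du)h}.
\]
Put $Z=X_t-iVX+iXG$ and $M=K_t-i[G,K]$. Differentiating $\cL X=XK$ and using \eqref{lax}, we find $\cL Z=ZK+XM$. The upper block $\tilde g$ of $Z$ has mean zero. If $\tilde h$ denotes the last row of $Z$, it follows that
\[
M=\av{u\tilde h},\qquad\tilde g=D^{-1}(u\tilde h-\tilde gK-gM),\qquad\tilde h=R(\kappa u^*\tilde g-\tilde hK-hM).
\]
For large $|\Im z|$, these equations and \eqref{crude} give $|\tilde g|_{\cW}\le C|\tilde h|_{\cW}$ and $|\tilde h|_{\cW}\le C|\Im z|^{-1}|\tilde h|_{\cW}$, where $C$ depends only on $\sup_t\|u(t)\|_1$. Hence $\tilde h=0$ and $M=0$, which is \eqref{Kt}. It follows that $\tr K$ and $\tr K^2$ are conserved.
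\end{proof}

\begin{proof}[Proof of Theorem \ref{t3.3}]
Only \eqref{align} remains to be shown. By \eqref{pauli}, \eqref{crude}, and \eqref{Kt}, along the orbit of $w\in\cI(v)$ we have
\[
\lambda_t=2\tr\big(\sigma\av{(Du)h}\big)\times\lambda=2\kappa\,(J\times\ell_r)\,z^{-r-1}+O(|z|^{-r-2}),
\]
uniformly in $t$. Integrating in $t$ and comparing coefficients yields
\begin{equation}\label{prec}
\frac{d}{dt}\ell_r=0,\qquad\frac{d}{dt}\ell_{r+1}=2\kappa\,J\times\ell_r.
\end{equation}
On $\cI(v)$ the function $\ell_{r+1}$ is bounded and $|\ell_r|$ is a positive constant. Integration of \eqref{prec} over $[0,T]$ proves \eqref{align}.
\end{proof}

\section{Raising the Order and Tilting the Axis}\label{s5}

Theorem \ref{t3.3} fixes the direction of the averaged current. To keep track of its length, for $v$ of finite order we set
\[
\alpha_T(v)=\min_{w\in\cI(v)}\be(w)\cdot J_T(w),\quad T>0.
\]
This is a bounded function of $T$. Since $\cI(v)$ is invariant and the axis is conserved, $T\alpha_T(v)$ is superadditive. By Fekete's lemma,
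\begin{equation}\label{alpha}
\alpha(v):=\lim_{T\to\infty}\alpha_T(v)=\sup_{T>0}\alpha_T(v).
\end{equation}

\begin{definition}\label{d5.1}
Let $v,v_n\in C^\infty$ have finite order and let $0\le c\le1$. We call $\{v_n\}$ a \emph{$c$-approximation} of $v$ if it is bounded in $H^2$, converges to $v$ in $H^1$, and has the following property. Whenever $w_n\in\cI(v_n)$ and $w_n\to w$ in $H^1$ along a subsequence, $\be(w_n)\cdot\be(w)\to c$ along that subsequence.
\end{definition}

Here $w\in\cI(v)$ by \eqref{closed}, so $\be(w)$ is defined.

\begin{lemma}\label{l5.2}
Let $\{v_n\}$ be a $c$-approximation of $v$. Then $\liminf_n\alpha(v_n)\ge c\,\alpha(v)$. Every open subset of $H^1$ containing $\cI(v)$ contains $\cI(v_n)$ for large $n$.
\end{lemma}
\begin{proof}
By \eqref{tame}, every sequence $w_n\in\cI(v_n)$ is precompact in $H^1$. With \eqref{closed}, this gives the second assertion.

Fix $T$, and let $w_n$ attain the minimum defining $\alpha_T(v_n)$. Pass to a subsequence along which $\alpha(v_n)$ tends to its lower limit, $w_n\to w$, and $\be(w_n)\to\be'$. Then $\be'\cdot\be(w)=c$. By \eqref{alpha}, and by \eqref{align} for the class $\cI(v)$,
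\[
\liminf_n\alpha(v_n)\ge\be'\cdot J_T(w)\ge c\,\be(w)\cdot J_T(w)-\frac{C(v)}T\ge c\,\alpha_T(v)-\frac{C(v)}T.
\]
Now let $T\to\infty$.
\end{proof}

We call a potential $v$ of finite order $r$ \emph{regular} if the differential of $(\ell_1,\dots,\ell_r)$ at $v$ maps onto $\R^{3r}$. It is then onto already on some finite-dimensional real subspace $\cY\subset C^\infty$.

\begin{lemma}\label{l5.3}
Every $v$ of finite order $r$ has a $1$-approximation by regular potentials of order $r$ that converge to $v$ in $C^\infty$ and have the axis $\be(v)$.
\end{lemma}
\begin{proof}
Fix $m\in\N$. For $a=(a_1,\dots,a_{r+1})\in(\C^2)^{r+1}$ put
\[
f_n=n^{-m}\sum_{\nu=1}^{r+1}a_\nu e^{i\nu nx},\qquad F_n(a)=\Big(n^{2m+1-j}\big(\ell_j(v+f_n)-\ell_j(v)\big)\Big)_{j=1}^r.
\]
Expand $K_j(v+f_n)$ by \eqref{Kj} and \eqref{form}. A term with exactly one factor from $f_n$ contains a Fourier coefficient of $v$ at a frequency of size at least $n/(2j)$. These terms decay faster than any power of $n$. The terms of $E_j$ with at least two such factors are $O(n^{j-2-2m})$. Therefore
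\[
F_n(a)\to F(a)=\Big(\kappa\sum_{\nu=1}^{r+1}\nu^{j-1}S(a_\nu)\Big)_{j=1}^r.
\]
Choose $a$ with $S(a_\nu)=(-1)^\nu\binom r{\nu-1}\be(v)$. Then $F(a)=0$. The differential $dF(a)$ is onto, because all $a_\nu\ne0$ and the Vandermonde matrix has full rank.

Lemma \ref{lA} now gives regular potentials with the same $\ell_1,\dots,\ell_r$ as $v$ that tend to $v$ in $H^{m-1}$. As $m$ is arbitrary, there is a sequence $v_n$ of such potentials tending to $v$ in $C^\infty$. If $w_n\in\cI(v_n)$ and $w_n\to w$ in $H^1$, then $w_n\to w$ in $C^\infty$ by \eqref{tame}. Hence $\be(w_n)\to\be(w)$.
\end{proof}

The next lemma is the main step. Three high Fourier modes cancel the leading coefficients of $\lambda$, and isospectrality ties the new axis to the old one on the entire class.

\begin{lemma}\label{l5.4}
Let $v$ be regular of order $r=2q+1$, $q\ge2$. Then $v$ has a $1$-approximation by potentials $v_n$ of order $r+3$ such that $v_n\to v$ in $H^{q-1}$ and $\be(v_n)\to\be(v)$.
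\end{lemma}
\begin{proof}
First consider any sequence $f_n\in C^\infty$ satisfying
\begin{equation}\label{two}
f_n\to f\text{ in }H^1,\qquad\|f_n\|_j\le C_jn^{j-q}\text{ for all integers }j\ge q.
\end{equation}
By interpolation, $f_n\to f$ in $H^{q-1/2}$ and the bounds hold for all real $j\ge q$. Lemma \ref{l2.2} gives $E_r(f_n)\to E_r(f)$, and $E_{r+l}(f_n)=O(n^{l-1})$ for $l\ge1$. Hence, for every real polynomial $Q(\xi)=\sum_lQ_l\xi^l$,
\begin{equation}\label{Q}
\sum_lQ_ln^{-l}K_{r+l}(f_n)=\kappa\big\langle\big(Q(D/n)D^qf_n\big)(D^qf_n)^*\big\rangle+Q(0)E_r(f)+o(1).
\end{equation}

To construct $v_n$, take $\psi\in\cY$ and $a\in(\C^2)^3$, and put
\begin{gather*}
f_n=v+\psi+n^{-q}\sum_{\nu=1}^3a_\nu e^{-i\nu nx},\\
F_n(\psi,a)=\big(\ell_1,\dots,\ell_r,\,n^{-1}\ell_{r+1},\,n^{-2}\ell_{r+2}\big)(f_n).
\end{gather*}
Then \eqref{two} holds with $f=v+\psi$. The maps $\ell_1,\dots,\ell_{r-1}$ are continuous on $H^{q-1/2}$. Together with \eqref{Q}, this shows that $F_n$ converges pointwise to a map $F$. Its first $r-1$ components are the $\ell_j(v+\psi)$, and its last three are
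\[
\ell_r(v+\psi)+\sum_{\nu=1}^3\beta_\nu,\qquad-\sum_{\nu=1}^3\nu\beta_\nu,\qquad\sum_{\nu=1}^3\nu^2\beta_\nu,\qquad\text{where }\beta_\nu=\kappa\nu^{2q}S(a_\nu).
\]
Choose $a$ so that $(\beta_1,\beta_2,\beta_3)=(-3\ell_r(v),3\ell_r(v),-\ell_r(v))$. Then $F(0,a)=0$. The differential at this point is block triangular, and it is onto since $v$ is regular and all $a_\nu\ne0$. Lemma \ref{lA} gives zeros $(\psi_n,a_n)\to(0,a)$ of $F_n$. Let $v_n$ be the corresponding potentials. They have order at least $r+3$ and satisfy \eqref{two} with limit $v$. In particular, they are bounded in $H^2$ and converge in $H^{q-1}$.

Now let $w_n\in\cI(v_n)$ and $w_n\to w$ in $H^1$ along a subsequence. Then $w\in\cI(v)$, and $w_n$ satisfies \eqref{two} by \eqref{tame}. Set
\[
\chi(\xi)=(1+\xi)(1+\xi/2)(1+\xi/3).
\]
The operator $\chi(D/n)$ annihilates the three added modes, so $\chi(D/n)D^qv_n\to D^qv$ in $L^2$. Take the trace of \eqref{Q} with $Q=\chi^2$, once for $v_n$ and once for $w_n$. The left-hand sides agree by Lemma \ref{l4.1}. Therefore
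\[
\kappa\|\chi(D/n)D^qw_n\|_0^2+\tr E_r(w)\to\tr K_r(v)=\tr K_r(w),
\]
that is, $\|\chi(D/n)D^qw_n\|_0\to\|D^qw\|_0$. The Fourier coefficients converge as well, so $\chi(D/n)D^qw_n\to D^qw$ strongly in $L^2$. Since $D^qw_n\to D^qw$ weakly, the right-hand side of \eqref{Q} with $Q=\chi$ and $f_n=w_n$ tends to $K_r(w)$. As $\ell_r$, $\ell_{r+1}$, $\ell_{r+2}$ vanish at $w_n$, we conclude that
\begin{equation}\label{lock}
\frac{\ell_{r+3}(w_n)}{6n^3}\to\ell_r(w)\ne0.
\end{equation}
The choice $w_n=v_n$ shows that $v_n$ has order $r+3$ for large $n$ and that $\be(v_n)\to\be(v)$. In general, \eqref{lock} gives $\be(w_n)\to\be(w)$.
\end{proof}

\begin{lemma}\label{l5.5}
Let $v$ be regular of order $r+1\ge2$, and let $\be'\in\bS^2$ satisfy $c=\be'\cdot\be(v)\ge0$. Then $v$ has a $c$-approximation by potentials of order $r$ that converge to $v$ in $C^\infty$ and have the axis $\be'$.
\end{lemma}
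\begin{proof}
By the implicit function theorem, there are $v_n\to v$ in $v+\cY$ with $\ell_j(v_n)=0$ for $j<r$ and $\ell_r(v_n)=\be'/n$. Let $w_n\in\cI(v_n)$ and $w_n\to w$ in $H^1$. The convergence holds in $C^\infty$ by \eqref{tame}. Lemma \ref{l4.1} gives
\[
\be(w_n)\cdot\ell_{r+1}(w_n)=\be'\cdot\ell_{r+1}(v_n)\to c\,|\ell_{r+1}(v)|=c\,|\ell_{r+1}(w)|.
\]
Since $\ell_{r+1}(w_n)\to\ell_{r+1}(w)$, we obtain $\be(w_n)\cdot\be(w)\to c$.
\end{proof}

\begin{corollary}\label{c5.6}
Let $v$ have order $2q+1\ge5$ and $\alpha(v)>0$. Let $\cO\supset\cI(v)$ be open in $H^1$, let $\be'\in\bS^2$ satisfy $\be'\cdot\be(v)>0$, and let $\eta>0$. Then there is $v'\in C^\infty$ of order $2q+3$ with
\[
\be(v')=\be',\quad\|v'-v\|_{q-1}<\eta,\quad\cI(v')\subset\cO,\quad\alpha(v')>(\be'\cdot\be(v))\,\alpha(v)-\eta.
\]
\end{corollary}
\begin{proof}
Apply Lemmas \ref{l5.3}, \ref{l5.4}, and \ref{l5.3} in turn, each time selecting a sufficiently late term of the sequence. By Lemma \ref{l5.2}, for any $\eta'>0$ we obtain a regular $\tilde v$ of order $2q+4$ with
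\[
\|\tilde v-v\|_{q-1}<\eta',\quad|\be(\tilde v)-\be(v)|<\eta',\quad\cI(\tilde v)\subset\cO,\quad\alpha(\tilde v)>\alpha(v)-\eta'.
\]
Take $\eta'$ small and apply Lemmas \ref{l5.5} and \ref{l5.2} to $\tilde v$.
\end{proof}

\section{Potentials of Small Amplitude}\label{s6}

To start the iteration we need a small potential of high order with $\alpha>0$. For a finite set $\Omega\subset\Z$ with $r\ge2$ elements, put
\[
c_k=\prod_{l\in\Omega\setminus\{k\}}\frac1{k-l},\quad k\in\Omega,\qquad\gamma(\Omega)=\sum_{k,l\in\Omega,\ k\ne l}\frac{|c_k|\,c_l}{l-k}.
\]
By Lagrange interpolation, the $c_k$ form the unique solution of
\begin{equation}\label{vdm}
\sum_{k\in\Omega}k^{j-1}c_k=\delta_{j,r},\quad1\le j\le r.
\end{equation}

\begin{lemma}\label{l6.1}
For every $r\ge2$ there is a set $\Omega$ of $r$ integers such that $\max\Omega=0$, $\gamma(\Omega)>0$, and the differences $k-l$ with $k,l\in\Omega$, $k\ne l$, are distinct.
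\end{lemma}
\begin{proof}
One has $\gamma(\{-1,0\})=2$. Adjoining a point $-m$ to $\Omega$ replaces each $c_k$ by $c_k/(k+m)$ and creates a coefficient of size $O(m^{-2})$. Hence $m^2\gamma(\Omega\cup\{-m\})\to\gamma(\Omega)$ as $m\to\infty$. For large $m$ the differences remain distinct, and the lemma follows by induction.
\end{proof}

\begin{lemma}\label{l6.2}
Let $r\ge3$, $\delta>0$, and $\be_0\in\bS^2$. Every neighborhood of zero in $C^\infty$ contains a potential $v$ of order $r$ and axis $\be_0$ such that, for some $A,B>0$,
\begin{equation}\label{start}
|S(\av w)-\kappa A\,\be(w)|<\delta A/2,\qquad|J(w)-B\,\be(w)|<\delta B/2,\qquad w\in\cI(v).
\end{equation}
\end{lemma}
\begin{proof}
Take $\Omega$ from Lemma \ref{l6.1}, so that $c_0>0$. For $a\in(\C^2)^\Omega$ let $f_a=\sum_{k\in\Omega}a_ke^{ikx}$. Since $E_j$ has no terms of degree less than four,
\[
n^2\ell_j(f_a/n)\to\kappa\sum_{k\in\Omega}k^{j-1}S(a_k).
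\]
Choose $a$ with $S(a_k)=\kappa c_k\be_0$. For $j\le r$ the limit then equals $\delta_{j,r}\be_0$, and the differential of these $r$ components is onto. By Lemma \ref{lA} there are $a_n\to a$ such that $v_n=f_{a_n}/n$ satisfies $\ell_j(v_n)=n^{-2}\delta_{j,r}\be_0$ for $j\le r$.

Let $w_n\in\cI(v_n)$. By \eqref{tame}, every subsequence has a further subsequence along which $nw_n\to f$ in $C^\infty$ and $\be(w_n)\to\be$. Passing to the limit in $n^2\tr K_j(w_n)=n^2\tr K_j(v_n)$ gives
\[
\sum_{k\in\Z}Q(k)|\hat f(k)|^2=\sum_{k\in\Omega}Q(k)|a_k|^2
\]
for every polynomial $Q$. The choice $Q(\xi)=\prod_{k\in\Omega}(\xi-k)^2$ shows that $\hat f$ is supported in $\Omega$. By Lemma \ref{l4.1}, $n^2\ell_j(w_n)=\delta_{j,r}\be(w_n)$ for $j\le r$. In the limit, \eqref{vdm} yields
\[
S(\hat f(k))=\kappa c_k\be,\qquad|\hat f(k)|^2=|c_k|,\qquad k\in\Omega.
\]
In particular, $n^2S(\av{w_n})\to\kappa c_0\be$.

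Since the differences in $\Omega$ are distinct,
\[
E_2(f)=\sum_{k,l\in\Omega,\ k\ne l}\frac{|\hat f(k)|^2}{k-l}\,\hat f(l)\hat f(l)^*,\qquad\tr(\sigma E_2(f))=-\kappa\gamma(\Omega)\be.
\]
Moreover, $0=\ell_2(w_n)=\kappa J(w_n)+\Re\tr(\sigma E_2(w_n))$, and $E_2$ is homogeneous of degree four. Thus $n^4J(w_n)\to\gamma(\Omega)\be$.

As the $w_n\in\cI(v_n)$ were arbitrary, \eqref{start} holds for large $n$ with $v=v_n$, $A=c_0n^{-2}$, and $B=\gamma(\Omega)n^{-4}$.
\end{proof}

\section{Proofs of Theorem \ref{t3.1} and Corollary \ref{c3.2}}\label{s7}

\begin{proof}[Proof of Theorem \ref{t3.1}]
We first choose the axes. Join consecutive points of a dense sequence in $\bS^2$ by shortest arcs, and divide the $j$th arc into $m_j$ equal parts. List the division points in order as $\be_0,\be_1,\dots$. The angles $\theta_N$ between $\be_N$ and $\be_{N+1}$ satisfy $\sum_N\theta_N^2\le\pi^2\sum_jm_j^{-1}$. If the $m_j$ are large enough, then all $\theta_N<\pi/2$ and
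\begin{equation}\label{zeno}
\prod_{N\ge0}\cos\theta_N>1-\delta.
\end{equation}
Every point of $\bS^2$ is a limit point of $\{\be_N\}$.

By \eqref{tame} there is $\varepsilon'\in(0,1)$ such that $\cI(v)$ lies in the ball $\|w\|_s\le\varepsilon/2$ whenever $v$ is smooth and $\|v\|_s<\varepsilon'$. Let $v_0$, $A$, $B$ be given by Lemma \ref{l6.2} with $r=2s+3$ and $\|v_0\|_s<\varepsilon'/2$. By \eqref{start}, $\alpha(v_0)>(1-\delta)B$, and $\cI(v_0)$ is contained in the open set
\[
\cO=\big\{w\in H^1\,:\,\big||\av w|^2-A\big|<\delta A,\ \ |B^{-1}J(w)-\kappa A^{-1}S(\av w)|<\delta\big\}.
\]

We construct inductively smooth $v_N$ of order $2(s+N)+3$ such that
\begin{equation}\label{ind}
\be(v_N)=\be_N,\qquad\cI(v_N)\subset\cO,\qquad\alpha(v_N)>(1-\delta)B\prod_{M<N}\cos\theta_M.
\end{equation}
Suppose $v_N$ is given. By \eqref{alpha} and \eqref{zeno} there is $T_N>N$ with $\alpha_{T_N}(v_N)>(1-2\delta)B$. Since $J_{-T}(w)=J_T(\Phi^{-T}w)$, both inequalities
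\begin{equation}\label{keep1}
\be_N\cdot J_{\pm T_N}(w)>(1-2\delta)B
\end{equation}
hold for $w=v_N$. By Lemma \ref{l2.4} there is $y_N>N$ such that, for $w=v_N$, the matrix $K(iy_N;w)$ has distinct eigenvalues and an eigenprojection $P$ with
\begin{equation}\label{keep2}
|P-(I+\be_N\cdot\sigma)/2|<2^{-N}.
\end{equation}
By continuity, there is $\rho_N>0$ such that \eqref{keep1} and \eqref{keep2} hold whenever $\|w-v_N\|_1<\rho_N$. Corollary \ref{c5.6}, with $q=s+N+1$ and $\eta$ small, gives $v_{N+1}$ satisfying \eqref{ind} and
\[
\|v_{N+1}-v_N\|_{s+N}<2^{-N-2}\min\{\varepsilon',\rho_0,\dots,\rho_N\}.
\]

The sequence $v_N$ converges in $C^\infty$ to some $u_0$, with $\|u_0\|_s<\varepsilon'$ and $\|u_0-v_N\|_1<\rho_N$ for all $N$. Put $u(t)=\Phi^tu_0$. Assertion $(i)$ follows from Lemmas \ref{l4.1} and \ref{l4.2}. Every $\ell_j$ vanishes at $u_0$ by continuity, and \eqref{keep2} holds at $u_0$ for all $N$. This proves $(iii)$.

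Since $\Phi^tv_N\in\cO$, the solution $u$ stays in the closure of $\cO$. Hence $||\av{u(t)}|^2-A|\le\delta A$ for all $t$, and \eqref{keep1} for $w=u_0$ gives
\[
\frac1T\int_0^T\kappa\,\be_N\cdot S(\av{u(t)})\,dt\ge(1-3\delta)A,\qquad T=\pm T_N.
\]
Let $p$ be a unit vector. Choose one subsequence with $\kappa\be_N\to-S(p)$ and one with $\kappa\be_N\to S(p)$. By \eqref{stokes}, they give the first and the second inequality in \eqref{main}, respectively.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3.2}]
Take a solution from Theorem \ref{t3.1} whose orbit closure lies in $\cU$. If it were asymptotically almost periodic in one time direction, so would be the function $|p^*\av{u(t)}|^2$. This function would then have a mean value in that direction, contrary to \eqref{main}.

Suppose that functions $\zeta_j$ as in $(ii)$ exist. The orbit closure is compact. By the Stone--Weierstrass theorem, the function $w\mapsto|p^*\av w|^2$ on it is a uniform limit of polynomials in the $\zeta_j$ and $\bar\zeta_j$. Then $|p^*\av{u(t)}|^2$ is almost periodic, which again contradicts \eqref{main}.
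\end{proof}

\section{Concluding Remarks}\label{s8}

\begin{remark}
Equation \eqref{prec} explains the construction. A tilt creates a tiny new conserved vector, about which the previously conserved one slowly precesses. Averaging over the precession projects the mean current onto the new axis. A tilt by $\theta$ thus costs only the factor $\cos\theta$, so the axis can travel an infinite distance at a small total cost. For the scalar NLS equation $K$ is a number, and there is no axis to tilt.
\end{remark}

\begin{remark}
In \cite{GT09} the decisive property of the Floquet quotients is boundedness. Here it is convergence at infinity. In Theorem \ref{t3.1} the numerator and the denominator in \eqref{proj} both decay faster than any power, so the failure is invisible in their asymptotic expansions.
\end{remark}

\begin{remark}
Adding zero components extends Corollary \ref{c3.2} to the vector NLS equation with any number $n\ge2$ of components. The scaling $u\mapsto mu(m^2t,mx)$, $m\in\N$, gives solutions without time averages of arbitrarily large mass.
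\end{remark}

\begin{remark}
Our data satisfy the infinitely many conditions $\ell_j=0$, and we make no claim that their behavior is generic. Nor do we prove that solutions of finite order are asymptotically almost periodic. The frequencies in Lemma \ref{l5.4} are chosen by compactness, so the construction gives no bound on the times $T_N$ and leaves the case of real-analytic data open.
\end{remark}

\appendix
\section{Almost Periodicity and a Lemma on Polynomial Maps}\label{A}

A function from $\R$ to a Banach space is \emph{almost periodic} if it is a uniform limit of finite sums $\sum_jb_je^{i\omega_jt}$ with real $\omega_j$. A continuous function is \emph{asymptotically almost periodic} as $t\to+\infty$ if it differs from an almost periodic function by $o(1)$ in that limit, and similarly as $t\to-\infty$. Both classes are preserved by bounded linear maps and, in the scalar case, by products and conjugation. The averages $T^{-1}\int_0^T$ of such a function converge in the relevant direction, because those of finite sums do.

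\begin{lemma}\label{lA}
Let $F_n\colon\R^a\to\R^b$ be polynomial maps of uniformly bounded degree that converge pointwise to $F$. Suppose that $F(x_0)=0$ and that $dF(x_0)$ is onto. Then for large $n$ there are points $x_n\to x_0$ such that $F_n(x_n)=0$ and $dF_n(x_n)$ is onto.
\end{lemma}
\begin{proof}
The coefficients converge, so $F_n\to F$ in $C^1$ on compact sets. Let $L$ be a right inverse of $dF(x_0)$. On a sufficiently small closed ball about $0$ in $\R^b$, and for large $n$, the map $\xi\mapsto\xi-F_n(x_0+L\xi)$ has Lipschitz constant at most $1/2$. Its value at $0$ tends to zero. It therefore has a fixed point $\xi_n\to0$. Take $x_n=x_0+L\xi_n$ and note that $dF_n(x_n)\to dF(x_0)$.
\end{proof}

\end{document}
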